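\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\H{{\mathcal H}}
\def\SL{\operatorname{SL}}
\def\Aut{\operatorname{Aut}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[]{Minimality of building groups and the Howe--Moore property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider totally disconnected locally compact groups acting properly and Weyl-transitively on a thick building of finite rank. Every such group is shown to be totally minimal. The rank one mechanism behind this fact also gives a polynomial decay estimate for matrix coefficients. The estimate is uniform over all unitary representations, and it needs neither a spectral gap nor large thickness.

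This allows us to decide which of these groups have the Howe--Moore property. For a non-compact group $G$ in this class, three statements are equivalent:
\begin{enumerate}
\item $G$ has the Howe--Moore property;
\item every proper open subgroup of $G$ is compact;
\item the building has irreducible affine or compact hyperbolic type, and $G$ has no proper open subgroup of finite index.
\end{enumerate}
In particular, complete Kac--Moody groups of compact hyperbolic type have the Howe--Moore property over every finite field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Simple algebraic groups over local fields are rigid in two related ways. Their topology cannot be weakened \cite{RS,BG,MS}, and the coefficients of their non-trivial irreducible unitary representations vanish at infinity \cite{HM}. The books \cite{DPS} and \cite{BHV} give background on minimal groups and on unitary representations, respectively.

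Topological groups are assumed to be Hausdorff, and unitary representations to be strongly continuous. A topological group is \emph{minimal} if no Hausdorff group topology on it is strictly coarser than the given one. It is \emph{totally minimal} if all its Hausdorff quotients are minimal. A unitary representation $\pi$ of a locally compact group $G$ is \emph{mixing} if every coefficient $g\mapsto\langle\pi(g)\xi,\eta\rangle$ vanishes at infinity. It is \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. The group $G$ has the \emph{Howe--Moore property} if every unitary representation without non-zero invariant vectors is mixing.

\vskip 0.2cm
We work with \emph{Weyl-transitive groups} (Definition \ref{d:WT}). These act properly on a thick building, and transitively on the pairs of chambers at each given Weyl distance. The class contains:
\begin{itemize}
\item $\SL(n,\F)$, for a non-archimedean local field $\F$;
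\item closed non-compact type-preserving automorphism groups of locally finite thick trees which are $2$-transitive on the boundary;
\item totally disconnected groups with a BN-pair of finite rank whose subgroup $B$ is compact and open;
\item complete Kac--Moody groups over finite fields.
\end{itemize}

\subsection{Main results}

In a Howe--Moore group every proper open subgroup is compact. For decades the only known non-compact examples came from simple groups over local fields and from trees; see \cite{CCLTV,Cio}. Caprace and Marquis \cite{CM} showed that complete Kac--Moody groups of compact hyperbolic type also have only compact proper open subgroups. This makes them the natural test case for the following problem.

\begin{question}\label{q:main}
Which Weyl-transitive groups have the Howe--Moore property? Does it hold for the complete Kac--Moody groups of compact hyperbolic type over every finite field?
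\end{question}

We answer both parts. Under a lower bound on the thickness, the second part was answered by Thom \cite{Th}; see \S\ref{s:known}.

Our minimality argument takes its first step from the proof by Megrelishvili and Shlossberg \cite[Theorem 4.3]{MS} that $\SL(n,\F)$ is totally minimal. They discard a compact factor, and then control the diagonal part through the $n-1$ simple root subgroups \cite[Proposition 3.16]{MS}. For a single root, a short computation turns a large element into a fixed non-zero one, which a Hausdorff topology must keep away from the identity \cite[Proposition 3.2]{MS}. A Weyl-transitive group need not come with root subgroups or a torus. We discard the compact stabilizer of a chamber, and the panels of that chamber play a role similar to that of the simple roots.

The first outcome is Theorem \ref{t:min}: \emph{every Weyl-transitive group is totally minimal}, whatever its Coxeter type.

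In a unitary representation each panel gives a self-adjoint contraction, which shortens every vector that it moves. For buildings of irreducible affine or compact hyperbolic type we deduce in Theorem \ref{t:rate} an explicit polynomial decay estimate. Its constants depend only on the Coxeter diagram. It follows that every weakly mixing representation is mixing (Corollary \ref{c:mix}). Total minimality takes care of the finite-dimensional representations, and we arrive at the following statement (Theorems \ref{t:HM} and \ref{t:KM}).

\begin{theorem}\label{t:intro}
For a non-compact Weyl-transitive group $G$ of type $(W,S)$, these statements are equivalent:
\begin{enumerate}
\item $G$ has the Howe--Moore property;
\item every proper open subgroup of $G$ is compact;
\item $(W,S)$ is irreducible affine or compact hyperbolic, and $G$ has no proper open subgroup of finite index.
\end{enumerate}
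A non-compact complete Kac--Moody group over an arbitrary finite field satisfies them exactly when its Weyl group is irreducible affine or compact hyperbolic.
\end{theorem}

We also show that every Weyl-transitive group of one of these types has either property~(T) or the Haagerup property (Corollary \ref{c:BP}).

\subsection{Some known results}\label{s:known}

Howe and Moore \cite{HM} proved their theorem for simple groups over local fields. Groups acting on trees were treated by Lubotzky--Mozes \cite{LM} and Burger--Mozes \cite{BM}. Ciobotaru \cite{Cio} gave a common proof, which covers topologically simple strongly transitive groups of affine type. These arguments use a commutative family of translations from a Cartan decomposition. A compact hyperbolic Coxeter group has no abelian subgroup of finite index, so they do not extend to that case.

The closest work known to us is a recent preprint of Thom \cite{Th}. We report its contents from memory, and no proof below relies on it. It shows that a unitary representation of a Weyl-transitive group is mixing unless its restriction to a parabolic subgroup of minimal non-spherical type is amenable in the sense of Bekka. The Howe--Moore property is then deduced for groups of minimal non-spherical type without non-trivial compact quotients, provided that the thickness is large enough. Large thickness is also the setting in which Dymara and Januszkiewicz \cite{DJ} obtain property~(T). What is new in Theorem \ref{t:intro} is that no such bound is assumed. Our estimate applies equally to representations with almost invariant vectors.

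Total minimality of connected semisimple Lie groups with finite center is due to Remus and Stoyanov \cite{RS}. Bader and Gelander \cite{BG} proved it for semisimple groups over all local fields. Carter and Willis \cite{CW} showed that continuous homomorphisms have closed range for large classes of groups acting on trees and buildings.

Several of our tools are borrowed. The averaging operators of Section \ref{s:decay} are the usual Iwahori--Hecke operators. The passage to Hilbert--Schmidt operators is classical, and it also underlies the notion of amenability used in \cite{Th}. Sakai \cite{Sa} proved norm convergence for products of orthogonal projections in which each projection recurs with bounded gaps. Lemma \ref{l:prod} is a quantitative variant of his theorem. Its proof adapts the analysis of greedy algorithms by DeVore and Temlyakov \cite{DT,Te}, which Borodin and Kopeck\'a \cite{BK} linked to products of projections.

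\section{Preliminaries}

\subsection{Buildings}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\ell$ be its length function. For $J\subseteq S$ put $W_J=\langle J\rangle$. As in \cite[Chapter 5]{AB}, a building of type $(W,S)$ is a set $\Delta$ of chambers with a Weyl distance $\delta\colon\Delta\times\Delta\to W$. We write
$$d(x,y)=\ell(\delta(x,y)),\qquad \Delta_w(x)=\{y\in\Delta:\ \delta(x,y)=w\}.$$
The \emph{$s$-panel} of $x$ is $\{x\}\cup\Delta_s(x)$, where $s\in S$. The building is \emph{thick} if every panel has at least three chambers.

\begin{fact}\label{f:build}\cite[\S5.1]{AB}
Let $x,z\in\Delta$, $w=\delta(x,z)$ and $s\in S$.
\begin{enumerate}
\item If $\ell(sw)>\ell(w)$, then $\delta(y,z)=sw$ for all $y\in\Delta_s(x)$.
\item If $\ell(sw)<\ell(w)$, then exactly one $y\in\Delta_s(x)$ satisfies $\delta(y,z)=sw$. Every other $y\in\Delta_s(x)$ satisfies $\delta(y,z)=w$.
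\end{enumerate}
\end{fact}

\subsection{Weyl-transitive groups}

\begin{definition}\label{d:WT}
A \emph{Weyl-transitive group of type $(W,S)$} is a totally disconnected locally compact group $G$ with a $\delta$-preserving action on a thick building $\Delta$ of type $(W,S)$, such that:
\begin{enumerate}
\item the stabilizer $G_x$ of each chamber $x$ is compact and open;
\item for each $w\in W$, the action on $\{(x,y):\delta(x,y)=w\}$ is transitive.
\end{enumerate}
\end{definition}

The action need not be faithful. We fix a chamber $c$ and put
$$B=G_c,\qquad B_w=\{g\in G:\ \delta(c,gc)=w\},\qquad |g|=d(c,gc).$$
For $J\subseteq S$ put $P_J=\bigcup_{w\in W_J}B_w$. We abbreviate $P_{\{s\}}=B\cup B_s$ to $P_s$.

\begin{lemma}\label{l:basic}
Let $G$ be a Weyl-transitive group.
\begin{enumerate}
\item Each $B_w$ is a single double coset of $B$. Each $\Delta_w(x)$ is finite, and its size does not depend on $x$.
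\item The sets $\{g:|g|\leq n\}$, $n\in\N$, are compact and open, and they cover $G$.
\item $P_J$ is an open subgroup. It is compact if and only if $W_J$ is finite, and it is proper if and only if $J\neq S$.
\item The subgroups $P_s$, $s\in S$, generate $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact group $B$ acts transitively on $\Delta_w(c)$ with open stabilizers, and $G$ is transitive on $\Delta$. This gives (1). Item (2) follows because $S$ is finite. The set $P_J$ is the stabilizer of the residue $\{x:\delta(c,x)\in W_J\}$, and it is a disjoint union of the non-empty compact open sets $B_w$, $w\in W_J$. This gives (3).

For (4), let $H$ be the subgroup generated by all $P_s$. If $h\in H$, then the $s$-panel of $hc$ is $hP_sc\subseteq Hc$. Any two chambers are joined by a gallery, so $Hc=\Delta$. Since $B\subseteq H$, we get $H=G$.
\end{proof}

We write $q_s=|\Delta_s(c)|$. Thickness means that $q_s\geq2$ for all $s\in S$.

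\subsection{Minimal infinite Coxeter systems}

Call $(W,S)$ \emph{minimal infinite} if $W$ is infinite and $W_J$ is finite for every $J\subsetneq S$.

\begin{fact}\label{f:Lanner}{\rm(Lann\'er; see \cite[\S6.9]{Da})}
A Coxeter system is minimal infinite if and only if it is irreducible affine or compact hyperbolic.
\end{fact}

\begin{definition}
Let $L\geq1$ be an integer. A word in $S$ is \emph{$L$-regular} if any $L$ consecutive letters of it include every element of $S$. An element of $W$ is \emph{$L$-regular} if it is represented by an $L$-regular reduced word.
\end{definition}

\begin{lemma}\label{l:reg}
Let $(W,S)$ be minimal infinite, and put
$$L(W)=1+\max\{\ell(u):\ u\in W_J,\ J\subsetneq S\}.$$
Then every reduced word is $L(W)$-regular.
\end{lemma}

\begin{proof}
Any $L(W)$ consecutive letters of a reduced word represent an element of length $L(W)$. Such an element lies in no $W_J$ with $J\subsetneq S$.
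\end{proof}

\section{Total minimality of Weyl-transitive groups}

The next lemma resembles the rank one computation of \cite[Proposition 3.2]{MS}. It shows that, however large $g\notin B$ is, the conjugate $gBg^{-1}$ meets a fixed compact set disjoint from $B$.

\begin{lemma}\label{l:rankone}
Let $g\in B_w$ and $s\in S$, with $\ell(sw)<\ell(w)$. Then $gBg^{-1}\cap B_s\neq\emptyset$.
\end{lemma}

\begin{proof}
Put $z=gc$. Since $q_s\geq2$, Fact \ref{f:build}(2) provides $y\in\Delta_s(c)$ with $\delta(y,z)=w=\delta(c,z)$. Choose $u\in G$ taking the pair $(c,z)$ to the pair $(y,z)$. Then $u\in G_z=gBg^{-1}$ and $\delta(c,uc)=s$.
\end{proof}

\begin{theorem}\label{t:min}
Every Weyl-transitive group $G$ is totally minimal. Consequently, a continuous homomorphism from $G$ to any topological group has closed image and is open onto that image.
\end{theorem}

\begin{proof}
Let $N$ be a closed normal subgroup of $G$, and let $f\colon G\to G/N$ be the quotient map. Let $\sigma$ be a Hausdorff group topology on $G/N$ which is coarser than the quotient topology. The two topologies agree on the compact subgroup $f(B)$, which is open in the quotient topology. So it suffices to prove that $f(B)$ is a $\sigma$-neighborhood of the identity.

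The subgroup $NB$ contains $B$. Hence each double coset $B_s$ is either contained in $NB$ or disjoint from it. Put
$$S_0=\{s\in S:\ B_s\cap NB=\emptyset\},\qquad C=\bigcup_{s\in S_0}B_s.$$
Then $f(B)$ and $f(C)$ are disjoint $\sigma$-compact sets, in the sense that they are compact for the topology $\sigma$. In particular $f(C)$ is $\sigma$-closed. Conjugation is jointly continuous for $\sigma$, and $f(B)$ is compact. So there is a $\sigma$-neighborhood $V$ of the identity such that
\begin{equation}\label{e:V}
xf(B)x^{-1}\cap f(C)=\emptyset\qquad\text{for all }x\in V.
\end{equation}

We show that $V\subseteq f(B)$. Given $x\in V$, choose $g\in f^{-1}(x)$ with $|g|$ as small as possible. Assume that $w=\delta(c,gc)\neq1$, and take $s\in S$ with $\ell(sw)<\ell(w)$.

If $s\in S_0$, then $gBg^{-1}$ meets $C$ by Lemma \ref{l:rankone}. This contradicts \eqref{e:V}.

If $s\notin S_0$, then $B_s\subseteq NB$, and therefore $\Delta_s(c)\subseteq Nc$. By Fact \ref{f:build}(2), some $y\in\Delta_s(c)$ has $d(y,gc)=|g|-1$. Write $y=nc$ with $n\in N$. Then $f(n^{-1}g)=x$ and $|n^{-1}g|=|g|-1$, against the choice of $g$.

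Thus $g\in B$, and $G/N$ is minimal.

Now let $\varphi$ be a continuous homomorphism from $G$ to a topological group. By minimality, the induced map $G/\ker\varphi\to\varphi(G)$ is a topological isomorphism. So $\varphi(G)$ is locally compact, hence closed.
\end{proof}

\begin{remark}
Applied to the Bruhat--Tits building of $\SL(n,\F)$, the theorem recovers the non-archimedean case of \cite[Theorem 4.3]{MS}, including characteristic $2$ (which is covered by \cite{BG}). Thickness cannot be dropped. An infinite Coxeter group acts Weyl-transitively on its thin building, but it is residually finite, so its discrete topology is not minimal.
\end{remark}

\begin{corollary}\label{c:fd}
The kernel of a finite-dimensional unitary representation $\rho$ of a Weyl-transitive group $G$ is open and has finite index.
\end{corollary}

\begin{proof}
The open subgroups of $G$ form a base at the identity, and a finite-dimensional unitary group has no small subgroups. So $\ker\rho$ is open. By Theorem \ref{t:min}, the discrete group $G/\ker\rho$ is topologically isomorphic to a closed subgroup of a compact group. Hence it is finite.
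\end{proof}

\section{Decay of matrix coefficients}\label{s:decay}

In this section $G$ is a Weyl-transitive group of type $(W,S)$, and $(\pi,\H)$ is a unitary representation of $G$. For a subgroup $H\leq G$, we denote by $\H^H$ the space of $H$-fixed vectors.

\subsection{The operators $T_w$}

For $\xi\in\H^B$ and a chamber $x=gc$, the vector $\xi_x=\pi(g)\xi$ depends only on $x$. Define
$$T_w\xi=\frac1{|\Delta_w(c)|}\sum_{x\in\Delta_w(c)}\xi_x .$$
Since $B$ permutes $\Delta_w(c)$, the operator $T_w$ is a contraction of $\H^B$ into itself. For $s\in S$, let $Q_s$ be the orthogonal projection of $\H^B$ onto $\H^B\ominus\H^{P_s}$.

\begin{lemma}\label{l:Hecke}\
\begin{enumerate}
\item $\langle\pi(g)\xi,\eta\rangle=\langle T_w\xi,\eta\rangle$ for all $\xi,\eta\in\H^B$ and $g\in B_w$.
\item If $\ell(sw)>\ell(w)$, then $T_{sw}=T_sT_w$.
\item $T_s=1-(1+q_s^{-1})Q_s$ for every $s\in S$.
\item $\sum_{s\in S}Q_s\H^B$ is dense in $\H^B\ominus\H^G$.
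\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $B$ fixes $\eta$ and is transitive on $\Delta_w(c)$. So $\langle\xi_x,\eta\rangle$ is the same for all $x\in\Delta_w(c)$.

(2) For a chamber $y$, the vector $(T_w\xi)_y$ is the average of $\xi_z$ over $z\in\Delta_w(y)$. The sets $\Delta_w(y)$, $y\in\Delta_s(c)$, have equal size. By Fact \ref{f:build} they partition $\Delta_{sw}(c)$. Averaging over $y\in\Delta_s(c)$ gives the formula.

(3) The average of $\xi_x$ over the whole $s$-panel of $c$ is the average of $\pi(g)\xi$ over $g\in P_s/B$. This is the orthogonal projection of $\xi$ onto $\H^{P_s}$. Hence $(1+q_sT_s)/(1+q_s)=1-Q_s$.

(4) The orthogonal complement of this sum in $\H^B$ is $\bigcap_s\H^{P_s}$. It equals $\H^G$ by Lemma \ref{l:basic}(4).
\end{proof}

\subsection{Products along regular words}

The next lemma concerns an arbitrary Hilbert space. The bound $3/2$ in it corresponds to the smallest possible value $q_s=2$.

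\begin{lemma}\label{l:prod}
Let $Q_s$, $s\in S$, be orthogonal projections of a Hilbert space, and let $T_s=1-\theta_sQ_s$ with $1\leq\theta_s\leq3/2$. If $s_n\cdots s_1$ is an $L$-regular word and $n\geq1$, then
$$\|T_{s_n}\cdots T_{s_1}Q_r\|\leq(L/n)^{1/(12L+2)}\qquad\text{for every }r\in S.$$
\end{lemma}

\begin{proof}
Fix a vector $x_0$ in the range of $Q_r$ with $\|x_0\|\leq1$. For $1\leq k\leq n$ put
$$x_k=T_{s_k}x_{k-1},\qquad v_k=x_{k-1}-x_k=\theta_{s_k}Q_{s_k}x_{k-1}.$$
Expanding the square, we find
\begin{equation}\label{e:loss}
\|x_k\|^2=\|x_{k-1}\|^2-\frac{2-\theta_{s_k}}{\theta_{s_k}}\,\|v_k\|^2\leq\|x_{k-1}\|^2-\tfrac13\|v_k\|^2 .
\end{equation}

Let $m=\lfloor n/L\rfloor$ and $t=1/(3L)$. For $0\leq j\leq m$ define
$$a_j=\|x_{jL}\|^2,\qquad M_j=1+\sum_{k=1}^{jL}\|v_k\|,$$
and for $0\leq j<m$ put $b_j=M_{j+1}-M_j$. By \eqref{e:loss}, the sequence $(a_j)$ is non-increasing and $\|x_n\|^2\leq a_m$. So we may assume that $0<a_j\leq1$ for all $j$. Summing \eqref{e:loss} over $jL<k\leq(j+1)L$ and using the Cauchy--Schwarz inequality, we obtain
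\begin{equation}\label{e:block}
a_{j+1}\leq a_j-tb_j^2\qquad(0\leq j<m).
\end{equation}

\begin{claim}\label{cl:1}
$a_j\leq M_jb_j$ for $0\leq j<m$.
\end{claim}

\begin{proof}
Let $s\in S$. By regularity, $s=s_k$ for some $k$ with $jL<k\leq(j+1)L$. Since $\theta_s\geq1$,
$$\|Q_sx_{jL}\|\leq\|Q_sx_{k-1}\|+\|x_{jL}-x_{k-1}\|\leq\|v_k\|+\sum_{jL<i<k}\|v_i\|\leq b_j .$$
Therefore $|\langle y,x_{jL}\rangle|\leq\|y\|b_j$ whenever $y$ lies in the range of some $Q_s$. This applies to each term on the right of
$$x_{jL}=x_0-\sum_{k=1}^{jL}v_k .$$
The norms of these terms add up to at most $M_j$. Taking the inner product with $x_{jL}$ proves the claim.
\end{proof}

\begin{claim}\label{cl:2}
$a_jM_j^{\,t}\leq1$ for $0\leq j\leq m$.
\end{claim}

\begin{proof}
For $j=0$ this says $a_0\leq1$. For $j<m$, inequality \eqref{e:block} and Claim \ref{cl:1} give
$$a_{j+1}\leq a_j\Bigl(1-\frac{tb_j}{M_j}\Bigr)\leq a_je^{-tb_j/M_j}\leq a_j\Bigl(1+\frac{b_j}{M_j}\Bigr)^{-t}=a_j\Bigl(\frac{M_j}{M_{j+1}}\Bigr)^{t}.$$
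So the sequence $(a_jM_j^{\,t})$ is non-increasing.
\end{proof}

The two claims yield $b_j\geq a_j/M_j\geq a_j^{1+1/t}$. Put $\beta=1+2/t=6L+1$. Then \eqref{e:block} gives $a_{j+1}\leq a_j(1-ta_j^{\beta})$. Since $(1-u)^{-\beta}\geq1+\beta u$ for $0\leq u<1$, it follows that
$$a_{j+1}^{-\beta}\geq a_j^{-\beta}+\beta t\geq a_j^{-\beta}+2 .$$
Hence $a_m^{-\beta}\geq1+2m>n/L$, and $\|x_n\|\leq a_m^{1/2}\leq(L/n)^{1/(2\beta)}$.
\end{proof}

\begin{theorem}\label{t:rate}
Let $w\neq1$ be an $L$-regular element of $W$. Then, in every unitary representation of $G$,
$$\|T_wQ_r\|\leq\bigl(L/\ell(w)\bigr)^{1/(12L+2)}\qquad\text{for all }r\in S.$$
If $(W,S)$ is minimal infinite, this holds with $L=L(W)$ for every $w\neq1$.
\end{theorem}

\begin{proof}
Write $w=s_n\cdots s_1$ as an $L$-regular reduced word. By Lemma \ref{l:Hecke}(2), $T_w=T_{s_n}\cdots T_{s_1}$. By Lemma \ref{l:Hecke}(3), Lemma \ref{l:prod} applies with $\theta_s=1+q_s^{-1}\in(1,3/2]$. The last assertion follows from Lemma \ref{l:reg}.
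\end{proof}

\begin{remark}
The factor $Q_r$ is what makes a spectral gap unnecessary. If $G$ does not have property~(T), as happens for trees, then some representation without invariant vectors has almost invariant $B$-fixed vectors. In that representation $\|T_w\|=1$ for all $w$.
\end{remark}

\subsection{Weakly mixing representations}

Let $G(L)$ be the union of the double cosets $B_w$ over all $L$-regular $w\in W$.

\begin{proposition}\label{p:sph}
Let $\xi,\eta\in\H^B$, and let $E$ be the orthogonal projection onto $\H^G$. For each fixed $L$,
$$\langle\pi(g)\xi,\eta\rangle\longrightarrow\langle E\xi,\eta\rangle\qquad\text{as }|g|\to\infty,\ g\in G(L).$$
\end{proposition}

\begin{proof}
Let $\varepsilon>0$. By Lemma \ref{l:Hecke}(4), there are $\xi_s\in\H^B$, $s\in S$, with $\|\xi-E\xi-\sum_sQ_s\xi_s\|<\varepsilon$. Each $T_w$ is a contraction which fixes $E\xi$. So Theorem \ref{t:rate} gives, for $L$-regular $w\neq1$,
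$$\|T_w\xi-E\xi\|\leq\varepsilon+\bigl(L/\ell(w)\bigr)^{1/(12L+2)}\sum_{s\in S}\|\xi_s\| .$$
Now use Lemma \ref{l:Hecke}(1).
\end{proof}

It remains to discard the compact group $B$, that is, to pass from $B$-fixed vectors to arbitrary ones.

\begin{theorem}\label{t:mix}
Suppose that $\pi$ is weakly mixing. Then for all $\xi,\eta\in\H$ and each fixed $L$,
$$\langle\pi(g)\xi,\eta\rangle\longrightarrow0\qquad\text{as }|g|\to\infty,\ g\in G(L).$$
\end{theorem}

\begin{proof}
Let $\Pi(g)A=\pi(g)A\pi(g)^{-1}$ be the representation of $G$ on the Hilbert--Schmidt operators of $\H$. It has no non-zero invariant vector. Indeed, if $A\neq0$ were invariant, then the eigenspace of $A^*A$ for a non-zero eigenvalue would be a finite-dimensional subrepresentation of $\pi$.

The vectors fixed by some open subgroup of $B$ are dense in $\H$. So we may assume that $\xi$ and $\eta$ are unit vectors of this kind. Then $\pi(B)\xi$ and $\pi(B)\eta$ span finite-dimensional subspaces. Let $p$ and $p'$ be the orthogonal projections onto them. Both are $B$-fixed vectors of $\Pi$, and
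$$|\langle\pi(g)\xi,\eta\rangle|^2\leq\|p'\pi(g)p\|_{\mathrm{HS}}^2=\tr\bigl(p'\pi(g)p\pi(g)^{-1}\bigr)=\langle\Pi(g)p,p'\rangle .$$
The right-hand side tends to $0$ by Proposition \ref{p:sph}, applied to $\Pi$.
\end{proof}

If $(W,S)$ is minimal infinite, then $G(L(W))=G$ by Lemma \ref{l:reg}. Together with Lemma \ref{l:basic}(2), this gives:

\begin{corollary}\label{c:mix}
For a Weyl-transitive group of minimal infinite type, every weakly mixing unitary representation is mixing.
\end{corollary}

The next corollary is a familiar consequence of the Howe--Moore property. Here it needs no assumption on subgroups of finite index.

\begin{corollary}\label{c:BP}
Let $G$ be a Weyl-transitive group of minimal infinite type. Every continuous affine isometric action of $G$ on a real Hilbert space is either bounded or proper. In particular, $G$ has property~{\rm(T)} or the Haagerup property.
\end{corollary}

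\begin{proof}
The compact group $B$ fixes a point $o$. By Schoenberg's theorem \cite[Appendix C]{BHV}, the function $\varphi(g)=\exp(-\|go-o\|^2)$ is continuous and positive definite. It equals $1$ on $B$, so it is the coefficient of a $B$-fixed vector. By Proposition \ref{p:sph}, $\varphi$ has a limit at infinity. If the limit is $0$, the action is proper. Otherwise the orbit of $o$ is bounded.

The group $G$ is compactly generated. If it does not have property~(T), then it has an unbounded action as above, by the Delorme--Guichardet theorem \cite[\S2.12]{BHV}. That action is proper, which is the Haagerup property.
\end{proof}

\begin{question}
Let $(W,S)$ be arbitrary. Suppose that the restriction of $\pi$ to every non-compact subgroup $P_J$ is weakly mixing. Must $\pi$ be mixing?
\end{question}

Our method does not decide this. Without a regularity assumption, an infinite product of three orthogonal projections may fail to converge strongly \cite{KM}.

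\section{Kac--Moody groups and the Howe--Moore property}

By Fact \ref{f:Lanner}, the next theorem is the first assertion of Theorem \ref{t:intro}.

\begin{theorem}\label{t:HM}
For a non-compact Weyl-transitive group $G$ of type $(W,S)$, these statements are equivalent:
\begin{enumerate}
\item $G$ has the Howe--Moore property;
\item every proper open subgroup of $G$ is compact;
\item $(W,S)$ is minimal infinite, and $G$ has no proper open subgroup of finite index.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$: This implication is well known. Let $H$ be a proper open subgroup. In $\ell^2(G/H)$, project the indicator of the point $H$ onto the orthogonal complement of the invariant vectors. The result is a non-zero $H$-fixed vector of a mixing representation. Its coefficient is a non-zero constant on the closed subgroup $H$, so $H$ is compact.

$(2)\Rightarrow(3)$: By Lemma \ref{l:basic}(3), $W$ is infinite and $W_J$ is finite for all $J\subsetneq S$. An open subgroup of finite index is non-compact, so it equals $G$.

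$(3)\Rightarrow(1)$: By Corollary \ref{c:fd}, $G$ acts trivially in every finite-dimensional unitary representation. So a representation without non-zero invariant vectors is weakly mixing. It is mixing by Corollary \ref{c:mix}.
\end{proof}

Let $A$ be a generalized Cartan matrix with Weyl group $(W,S)$ and simple roots $\alpha_s$, $s\in S$. Let $\F_q$ be a finite field. In the Kac--Moody group of Tits \cite{Ti} attached to $A$ and $\F_q$, let $\Lambda$ be the subgroup generated by the real root groups $U_\beta$. Real roots are identified with half-apartments of the fundamental apartment. The positive ones are those containing the fundamental chamber $c$.

\begin{fact}\label{f:KM}\
\begin{enumerate}
\item {\rm(\cite{Ti}, \cite[Chapter 8]{AB})} The group $\Lambda$ acts on a building $\Delta$ of type $(W,S)$ whose panels have $q+1$ chambers. The action preserves $\delta$ and is transitive on the pairs of chambers at each Weyl distance. For $w\in W$, the groups $U_\beta$ and $U_{w\beta}$ are conjugate in $\Lambda$.
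\item \cite[Proposition 4]{CR} For every $r$ there is $R$ such that $U_\beta$ fixes all chambers at distance at most $r$ from $c$ whenever $d(c,-\beta)\geq R$.
\end{enumerate}
\end{fact}

The \emph{complete Kac--Moody group} $G_A(q)$ is the closure of the image of $\Lambda$ in $\Aut(\Delta)$, with the topology of pointwise convergence \cite{RR}. Since $\Delta$ is locally finite and thick, $G_A(q)$ is a Weyl-transitive group. In particular, it is totally minimal for all $A$ and $q$.

\begin{theorem}\label{t:KM}
Suppose that $W$ is infinite, and let $q$ be any prime power. Then $G_A(q)$ has the Howe--Moore property if and only if $(W,S)$ is irreducible affine or compact hyperbolic.
\end{theorem}

\begin{proof}
Necessity follows from Theorem \ref{t:HM} and Fact \ref{f:Lanner}. Conversely, let $(W,S)$ be minimal infinite. An open subgroup of finite index contains an open normal subgroup. So, by Theorem \ref{t:HM}, it is enough to show that every open normal subgroup $N$ of $G_A(q)$ is the whole group.

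Being open, $N$ contains the pointwise stabilizer of some ball around $c$. A chamber of the fundamental apartment lies in $-\beta$ for only finitely many positive real roots $\beta$. Hence, for each $R$, only finitely many positive real roots satisfy $d(c,-\beta)<R$. By Fact \ref{f:KM}(2), $N$ contains the image of $U_\beta$ for all but finitely many positive real roots $\beta$.

Since $W$ is infinite, K\"onig's lemma gives an infinite reduced word $s_1s_2\cdots$. The roots $\beta_k=s_1\cdots s_{k-1}\alpha_{s_k}$ are positive and pairwise distinct. By Lemma \ref{l:reg}, each $s\in S$ equals $s_k$ for infinitely many $k$. So the $W$-orbit of each simple root contains a root $\beta$ for which the image of $U_\beta$ lies in $N$. Every real root is in the orbit of a simple root, and $N$ is normal. By Fact \ref{f:KM}(1), $N$ contains the images of all real root groups. Thus $N$ is dense. It is also closed, so $N=G_A(q)$.
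\end{proof}

\begin{example}
Take $q=2$ and
$$A=\begin{pmatrix}2&-1&-1\\-2&2&-1\\-2&-2&2\end{pmatrix}.$$
Then $W$ is the hyperbolic triangle group of type $(4,4,4)$, and each panel has only three chambers. The vertex links are generalized quadrangles of order $(2,2)$. Their normalized second eigenvalue is $2/3$, above the threshold $1/2$ in the usual spectral criterion for property~(T). Nevertheless, $G_A(2)$ has the Howe--Moore property by Theorem \ref{t:KM}. In particular, all its ergodic probability measure preserving actions are mixing. Here $L(W)=5$, so Theorem \ref{t:rate} reads $\|T_wQ_r\|\leq(5/\ell(w))^{1/62}$.
\end{example}

For simple groups over local fields, the decay of coefficients extends to isometric representations on reflexive Banach spaces \cite{Ve,BG}. The proof of Lemma \ref{l:prod} uses the inner product in an essential way.

\begin{question}
Let $A$ be of compact hyperbolic type. Consider a continuous isometric representation of $G_A(q)$ on a uniformly convex Banach space, without non-zero invariant vectors. Do its coefficients vanish at infinity?
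\end{question}

\end{document}
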